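# The basic locus of ramified unitary Rapoport–Zink spaces in every signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Trentin described the irreducible components of the basic Rapoport–Zink space for ramified GU(2,4) at self-dual level. We classify the components for GU(s,n−s), for all n≥3, all signatures and both hermitian spaces. Their orbits are indexed by explicit lattice paths. We determine the dimension and stabilizer of each component, and show that, up to perfection, it is birational to the product of an affine space and a symplectic or orthogonal Deligne–Lusztig variety.

## 1. Introduction

Let $p$ be odd and $k=\overline{\mathbb F}_p$. Let $E/\mathbb Q_p$ be a ramified quadratic extension, with uniformizer $\pi=-\bar\pi$. Fix $n\ge3$, $m=\lfloor n/2\rfloor$ and $1\le s\le m$. Let $\mathcal N$ be the height-zero supersingular Rapoport–Zink space of principally polarized $p$-divisible groups with $O_E$-action of signature $(s,n-s)$, satisfying the Kottwitz and Pappas conditions [Tr, §2].

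The framing object determines an $n$-dimensional hermitian space $C$ over $E$. Let $\sigma$ be the Frobenius of $\breve C=C\otimes_E\breve E$, and put $d(L)=\operatorname{length}(L+\sigma L)/L$ for a lattice $L\subset\breve C$. Dieudonné theory identifies the perfection of $\mathcal N_{\rm red}$ with
$$X=\{M\subset\breve C:\ M=M^\sharp,\ \ \pi\sigma M\subset M,\ \ d(M)\le s\},$$
a closed subscheme of the Witt vector affine Grassmannian ([RTW, §2], [Tr, §3], [Zh, §3]). The group $J=U(C)(\mathbb Q_p)$ acts on $X$. We work up to perfection, except with deformation rings.

Let $r$ be the Witt index of $C$. For even $n$ put $\varepsilon=m-r$, so $\varepsilon=0$ in the *split* case and $\varepsilon=1$ in the *non-split* case. A *vertex lattice* is a lattice $\Lambda\subset C$ with $\pi\Lambda\subset\Lambda^\sharp\subset\Lambda$. Its type $\dim\Lambda/\Lambda^\sharp$ is at most $2r$.

### Previous results

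- Rapoport–Terstiege–Wilson [RTW] treated $s=1$. He–Luo–Shi [HLS] extended this to other vertex levels.
- Trentin [Tr, Theorem 1.2] treated $(n,s)=(6,2)$, up to universal homeomorphism. The split case $(n,s)=(4,2)$ is fully Hodge–Newton decomposable, so it is covered by [GHN].
- For odd $n$ the level is very special. The orbits and stabilizers of top-dimensional components are then known, by work of Xiao–Zhu, Nie, Zhou–Zhu and He–Zhou–Zhu [XZ, Ni, ZZ, HZZ]; see also van den Hove [vdH]. I include odd $n$ for uniformity and claim no novelty there.
- For even $n$ the level is not special, and these general theorems do not apply. Schremmer–Viehmann [SV] study data of depth less than 2, and note that no dimension formula is known at general parahoric level.

To my knowledge, for even $n\ge8$ and $s\ge2$, neither the components nor the dimension of $X$ were known. Flatness of $\mathcal N$, proved by Luo [Lu] for $s<n/2$ and $p\ge 2s-1$, is not needed below.

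### Results

For a word $\omega\in\{+1,0,-1\}^m$, define its *heights* $h_i=\omega_1+\dots+\omega_i$, and put $c=h_m$. Its *weight* is the number of nonzero letters. Call $\omega$ a *path* if all $h_i\ge0$ and, in the non-split case, $\omega_m\ne+$. A path is *grounded* if $h_i=0$ whenever $\omega_i=0$. An index $i\le m$ is *late* if none of $\omega_{i+1},\dots,\omega_m$ is zero.

**Definition.** A path of weight $s$ is *admissible* in the following cases, with the indicated *excess* $\eta(\omega)$.

- **(O)** $n$ is odd and $\omega$ is grounded. Here $\eta(\omega)=0$.
- **(E1)** $n$ is even, $\omega$ is grounded, $h_i\le c+\varepsilon+1$ for all $i$, and $h_i\le c+\varepsilon$ for all late $i$. Here $\eta(\omega)=c$.
- **(E2)** $C$ is non-split, $\omega$ ends in $+0$, all other zeros have height $0$, and all $h_i\le1$. Here $\eta(\omega)=-1$.

Call $\omega$ *symplectic* if its last nonzero letter is $+$, and *orthogonal* otherwise.

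**Theorem A.**

1. The $J$-orbits of irreducible components of $X$ are in bijection with the admissible paths. The components of type $\omega$ have dimension $\frac12\big(s(n-s)+\eta(\omega)\big)$.
2. The components of type $\omega$ correspond $J$-equivariantly to the vertex lattices $\Lambda$ of type $2r$ if $\omega$ is symplectic, and to the self-dual lattices $\Lambda\subset C$ if $\omega$ is orthogonal. There is one component for each $\Lambda$, except that there are two when $C$ is non-split and $\omega_m=-$.
3. Each component of type $\omega$ has a dense open subset isomorphic to $D^\circ\times\mathbb A^a$. Here $D^\circ$ is dense open in a smooth projective variety $D_\omega$, defined in (6.1), which is the closure of a generalized Deligne–Lusztig variety for $\mathrm{Sp}(\Lambda/\Lambda^\sharp)$, respectively $\mathrm{SO}(\Lambda/\pi\Lambda)$.

For even $n$ we also compute local dimensions. For a subspace $W$ of the quadratic space $M/\pi M$, let $M_W\subset M$ be its preimage. Put
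$$\rho(M)=\min\{d(M_W):W\text{ Lagrangian}\},\qquad \eta(M)=s-\rho(M)-\varepsilon .$$

**Theorem B.** If $n$ is even, $M\in X(k)$ and $d(M)=s$, then $\dim_MX=\frac12\big(s(n-s)+\eta(M)\big)$.

**Corollary C.** Let $n$ be even. Then
$$\dim X=\tfrac12s(n-s+1)-\varepsilon .$$
The excesses of the components are exactly the integers $\eta\equiv s\pmod 2$ with $-\varepsilon\le\eta\le s-2\varepsilon$, except that $-\varepsilon$ does not occur when $s=m$.

*Proof.* The restrictions follow from the definition. In the split case the values are realized by $0^{m-s}(+-)^a+^c$ with $c\ge1$, and by $(+-)^{s/2}0^{m-s}$ with $s<m$. In the non-split case use $0^{m-s}(+-)^a+^{c+1}-$ and $0^{m-s-1}(+-)^a+0$. ∎

**Example: signature $(2,n-2)$, $n$ even.** There are $m-1$ orbits.

- The path $0^{i-1}+-\,0^{m-i-1}$ is admissible for $1\le i\le r-1$, and gives dimension $n-2$. Here $a=i$, and $D_\omega$ parametrizes isotropic flags $V_{i-1}\subset V_i\subset V_{i+1}$ with $V_{i-1}\subset\sigma V_i\subset V_{i+1}$. If $i=m-1$, the family of $V_m$ is fixed.
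- In the split case there is also the symplectic path $0^{m-2}++$, of dimension $n-1$.

For $n=6$ this is Trentin's list of components. Theorem A describes dense open subsets of the components; we do not determine how the components intersect.

**Method.** We cut $X$ by semi-infinite orbits, as in [GHKR, XZ]. Since $X$ is usually not equidimensional, the main problem is to decide which pieces lie in the closure of larger ones. Lower bounds from purity of the Newton stratification [dJO, HV] are too weak when applied on the whole deformation space. We apply purity on a degeneracy locus defined by $\rho$, and the resulting bound is sharp.

## 2. A decomposition indexed by paths

Write $i'=n+1-i$. After rescaling the form by a unit if $n$ is odd, choose a basis of $\breve C$ with $h(e_i,e_j)=\delta_{j,i'}$. We choose it fixed by $\sigma$, except that $\sigma$ exchanges $e_m$ and $e_{m+1}$ in the non-split case. For even $n$, let $t\in J$ exchange $e_m,e_{m+1}$ and fix the other $e_i$.

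Let $M_0$ be the lattice spanned by the $e_i$, and put $V=M_0/\pi M_0$. The subspaces $\langle e_1,\dots,e_i\rangle$ with $i\le r$ or $i\ge n-r$ form a rational flag of $\breve C$, which induces a flag $(F_i)$ of $V$. Let $P\subset J$ be its stabilizer, and let $N$ be the group of $\breve{\mathbb Q}_p$-points of the unipotent radical. Put $S=NM_0$ and $N_0=\operatorname{Stab}_N(M_0)$. The image $\bar N$ of $N_0$ is the upper unitriangular subgroup of $\mathrm{SO}(V)$.

**Lemma 2.1.** $S$ is the set of self-dual lattices with the same graded pieces as $M_0$, and $X\subset PS$.

*Proof.* Splitting off hyperbolic planes shows that a self-dual lattice is $N$-conjugate to
$$M_1\oplus\langle\pi^{a_i}e_i,\pi^{-a_i}e_{i'}:i\le r\rangle,$$
where $M_1$ is its middle graded piece. It remains to show that $M_1$ is standard when $\pi\sigma M_1\subset M_1$. This is clear in rank at most 1.

In rank 2, self-dual lattices are the edges of the tree of $SU_2$, and edges whose midpoints have distance $a$ have relative position $(a,-a)$. Since $\sigma$ reverses the standard edge, it moves every other edge by at least 2. ∎

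For $u\in N$, we have $uM_0\in X$ if and only if $u^{-1}\sigma(u)M_0$ belongs to
$$Y=\{M'\in S:\ \pi M'\subset M_0,\ \operatorname{length}(M'+M_0)/M_0\le s\}.$$
Identify $\pi^{-1}M_0/\pi M_0$ with $V\oplus\pi^{-1}V$. By Lemma 2.1, for $M'\in Y$ the subspace $M'/\pi M_0$ is a graph $\{v+\pi^{-1}\xi v\}$, where $\xi$ maps each step of the flag into the previous one. Such a graph is $\pi$-stable exactly when $\xi^2=0$, and is then self-dual exactly when $\xi$ is self-adjoint. Hence
$$Y\cong\{\xi=\xi^*:\ \xi^2=0,\ \operatorname{rk}\xi\le s,\ \xi\text{ strictly lowers }F_\bullet\}.$$
The isotropic subspace $\operatorname{im}\xi=\pi(M'+M_0)/\pi M_0$ depends $N_0$-equivariantly on $M'$.

Extend each word to length $n$ by $\omega_{i'}=-\omega_i$. The $\bar N$-orbits of isotropic subspaces are represented by the spaces $U_\omega=\langle e_i:\omega_i=+\rangle$. For $\omega$ of weight $w\le s$, put
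$$Y_\omega=\{\xi\in Y:\operatorname{im}\xi\in\bar NU_\omega\},\qquad X_\omega=\{uM_0:u\in N,\ u^{-1}\sigma(u)M_0\in Y_\omega\}.$$
In the non-split case $t\in P$ changes the sign of $\omega_m$, so we only consider words with $\omega_m\neq+$.

Extend the excess to all paths by
$$\eta(\omega)=\begin{cases}c-2\Sigma&n\text{ even},\\-2\Sigma&n\text{ odd},\end{cases}\qquad \Sigma=\sum_{j\le m,\ \omega_j=0}h_j .$$

**Lemma 2.2.** $Y_\omega$ is nonempty if and only if $\omega$ is a path. It is then irreducible of dimension $\frac12(w(n-w)+\eta(\omega))$.

*Proof.* Let $\Xi_\omega$ be the vector space of self-adjoint matrices supported on entries $(i,j)$ with $i<j$, $\omega_i=+$ and $\omega_j=-$. The fibre of $Y_\omega\to\bar NU_\omega$ over $U_\omega$ is the open subset of $\Xi_\omega$ where the rank is $w$.

If this subset is nonempty, every initial segment has at least as many pluses as minuses. Conversely, for a path, match each plus with a later minus as one matches brackets. The matrix of this matching lies in $\Xi_\omega$ and has rank $w$.

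Counting roots gives
$$\dim\bar NU_\omega=\#\{j<i:\omega_j=0,\ \omega_i=+\}+\tfrac12\#\{j<i:\omega_j=-,\ \omega_i=+,\ j\ne i'\},$$
$$\dim\Xi_\omega=\tfrac12\#\{i<j:\omega_i=+,\ \omega_j=-\}+\tfrac12\#\{i\le m:\omega_i=+\}.$$
The three terms with a factor $\frac12$ add up to $(w^2+c)/2$. In the remaining term, each of the $m-w$ pairs of zeros $j<j'$ contributes $w-h_j$. For odd $n$ the middle zero contributes $(w-c)/2$. Summing gives the formula. ∎

**Lemma 2.3.** For a path $\omega$, the scheme $X_\omega$ is pure of dimension $\dim Y_\omega$, and $N^\sigma$ permutes its irreducible components transitively.

*Proof.* Choose a bounded connected $\sigma$-stable group $N_1$ with $N_0\subset N_1\subset N$ and $Y_\omega\subset N_1M_0$. By Lang's theorem, $X_\omega$ is a disjoint union of $N^\sigma$-translates of $X_\omega\cap N_1M_0$.

Let $N_2\subset N_0$ be a $\sigma$-stable normal congruence subgroup of $N_1$, and consider
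$$N_1/N_0\longleftarrow N_1/N_2\xrightarrow{\ u\mapsto u^{-1}\sigma(u)\ }N_1/N_2\longrightarrow N_1/N_0.\tag{2.1}$$
The outer maps are torsors under a connected group. The middle map is finite étale and Galois with group $N_1^\sigma/N_2^\sigma$. The subschemes $X_\omega\cap N_1M_0$ on the left and $Y_\omega$ on the right have the same preimage. The lemma follows. ∎

Lift each $\xi\in\Xi_\omega$ to a self-adjoint matrix with Teichmüller entries. Then $1+\pi^{-1}\xi\in N$. After changing $u$ by an element of $N_0$, every $M\in X_\omega$ has the form
$$M=uM_0,\qquad u^{-1}\sigma(u)=(1+\pi^{-1}\xi)u_0,\tag{2.2}$$
with $\xi\in\Xi_\omega$ of rank $w$ and $u_0\in N_0$. By Lang's theorem, every such pair $(\xi,u_0)$ occurs.

The sets $PX_\omega$ cover $X$. They are disjoint, because $\omega$ records the position of $\pi(M+\sigma M)/\pi M$ relative to the flag induced on $M/\pi M$. An irreducible component $Z$ of $X$ is quasi-compact [RZ, Proposition 2.32], so it meets finitely many $P$-translates of $S$. Thus $Z$ is the closure of a $P$-translate of a component of $X_\omega$, for a unique path $\omega$. We call $\omega$ the *type* of $Z$.

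**Lemma 2.4.** The type of a component has weight $s$, except possibly when $C$ is non-split, $s=m$, and $\omega_m$ is the only zero.

*Proof.* In every other case with $w<s$, there is $z\le r$ with $\omega_z=0$. If $\xi\in\Xi_\omega$ has rank $w$ and $a\ne0$, then $\xi+a(\cdot,e_z)e_z$ lies in $Y$ and has rank $w+1$. Use (2.1) with $Y\subset N_1M_0$. Its maps are open, so $X_\omega$ lies in the closure of the locus $d>w$. ∎

## 3. The invariant $\eta(M)$

In this section $n=2m$. The function $\eta(M)$ is $J$-invariant. It is upper semicontinuous, since Lagrangians form a projective variety.

**Parity.** Suppose $L^\sharp=\pi^{-1}L$. The stabilizer of $L$ in the unitary group reduces to a symplectic group, so its determinants are $1$ modulo $\pi$. By the Cartan decomposition, every unitary $g$ satisfies
$$\det g\equiv(-1)^{\operatorname{length}(L+gL)/L}\pmod\pi .$$
All such lattices are conjugate, so they fall into two classes according to the parity of this length. Consequently, for any Frobenius-semilinear isometry in place of $\sigma$, the parity of $d(L)$ is independent of $L$. For $\sigma$ itself, a coordinate Lagrangian in $V$ shows that this parity is $\varepsilon$. Thus
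$$\rho(M)\equiv\varepsilon,\qquad\eta(M)\equiv s\pmod 2.\tag{3.1}$$

**Relations.** A *relation of rank $w$* on a quadratic space $V$ is a triple $(U',U,\psi)$. Here $U',U$ are isotropic of dimension $w$, and $\psi:U'^\perp/U'\to U^\perp/U$ is a $\sigma$-linear isometry. We identify it with
$$R=\{(a,b)\in U'^\perp\times U^\perp:\psi(\bar a)=\bar b\}.$$
Relations are exactly the Lagrangian subspaces of $V^{(\sigma)}\oplus V$, for the difference of the two forms. For any subspace $R\subset V^{(\sigma)}\oplus V$ and any $W\subset V$, put
$$\delta(W)=\dim\big(R\cap(W\times W)\big)-\dim W.$$
If $W\supset U'$ is Lagrangian, let $R(W)\supset U$ be the Lagrangian corresponding to it under $\psi$. The second projection shows that
$$\delta(W)=w-m+\dim(W\cap R(W)).\tag{3.2}$$

For $M\in X$, the map $v\mapsto(\bar v,\overline{\sigma v})$ identifies $(M\cap\sigma^{-1}M)/\pi(M\cap\sigma^{-1}M)$ with a relation $R_M$ of rank $d(M)$ on $M/\pi M$. Under this identification $R_M\cap(W\times W)$ corresponds to $M_W\cap\sigma^{-1}M_W$. Comparing lengths gives
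$$d(M_W)=d(M)-\delta(W).\tag{3.3}$$
In the form (2.2), put $\varphi=\bar u_0\sigma$. Then $R_M$ has $U=U_\omega$ and $U'=\varphi^{-1}U_\omega$, and $\psi$ is induced by $\varphi$.

**Lemma 3.1.** Let $R$ be a relation on $V$.

(a) Every isotropic $W_0$ lies in a Lagrangian $W$ with $\delta(W)\ge\delta(W_0)-1$.

(b) The maximum of $\delta$ on Lagrangians is attained at one containing $U'$.

(c) Suppose $(V,R)=\bigoplus_a(V_a,R_a)$, not necessarily orthogonally. Let $W_a$ be the image of $W\cap\bigoplus_{b\le a}V_b$ in $V_a$. Then $\delta(W)\le\sum_a\delta(W_a)$.

*Proof.* (a) Choose an isotropic $W_1\supset W_0$ that is maximal subject to $\delta(W_1)\ge\delta(W_0)$. The image of $R\cap(W_1^\perp\times W_1^\perp)$ is a relation on $W_1^\perp/W_1$. For $W_1\subset W\subset W_1^\perp$ we have $\delta(W)=\delta(W_1)+\delta(W/W_1)$.

By maximality, no isotropic line in $W_1^\perp/W_1$ has $\delta\ge0$. So the induced relation has rank zero, and it is the graph of a Frobenius with no stable isotropic line. An anisotropic space over $\mathbb F_p$ has dimension at most 2. Hence adding at most one line makes $W_1$ Lagrangian, and this lowers $\delta$ by at most one.

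(b) Let $W$ be Lagrangian and put $W_1=W\cap U'^\perp$. Since $R\cap(W\times W)=R\cap(W_1\times W)$, we have $\delta(W_1)\ge\delta(W)$. Since $U'\times0\subset R$, the Lagrangian $W_1+U'$ satisfies $\delta(W_1+U')\ge\delta(W_1)$.

(c) The graded pieces of $R\cap(W\times W)$ lie in the spaces $R_a\cap(W_a\times W_a)$. ∎

Let $\delta_M=d(M)-\rho(M)$. By (3.3), this is the maximum of $\delta$ on Lagrangians.

**Lemma 3.2.** Let $M\in X_\omega$ and $i\le r$. Then $\delta_M\ge h_i-1$, and $\delta_M\ge h_i$ if $i$ is late. In particular, $\rho(M)\le d(M)$ whenever $d(M)\ge1$.

*Proof.* Since $\varphi$ preserves $F_i$,
$$\delta(F_i)=\dim(F_i\cap U_\omega^\perp)+\dim(F_i\cap U_\omega)-i=h_i.$$
Lemma 3.1(a) gives the first bound. If $i$ is late, then $W=F_i+(U_\omega\cap F_i^\perp)$ is Lagrangian. It satisfies $\delta(W)\ge\delta(F_i)$ because $0\times U_\omega\subset R_M$. ∎

**Proposition 3.3.** Let $\omega$ be a path of weight $s$. Then $\eta(M)\ge\eta(\omega)$ for all $M\in X_\omega$. Equality holds for some $M$ if and only if $\omega$ is admissible.

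*Proof.* Here $\eta(M)=\delta_M-\varepsilon$. Put $h^*=\max_{i\le r}h_i\ge1$.

*Case I: $C$ is split, or $\omega_m=-$.* Then $r$ is late and $h_r=c+\varepsilon$. Lemma 3.2 gives $\eta(M)\ge c\ge\eta(\omega)$. Equality forces $\omega$ to be grounded and $\delta_M=c+\varepsilon$. Lemma 3.2 then gives (E1).

*Case II: $C$ is non-split and $\omega_m=0$.* Then $h_r=c$, $\eta(\omega)\le-c$ and $\eta(M)\ge h^*-2$.

- If $c\ge2$, the desired inequality is strict.
- If $c=1$, it holds, and equality forces (E2).
- If $c=0$, then $s$ is even, so $\eta(M)\ge0$ by (3.1). Equality forces $\omega$ to be grounded with $h^*\le2$, which is (E1).

Now let $\omega$ be admissible. Put $\beta=\eta(\omega)+\varepsilon+1$. By (3.1), it suffices to choose $\bar u_0\in\bar N$ so that $\delta(W)\le\beta$ for all subspaces $W$.

For $\bar u_0=1$, the relation is a direct sum over the coordinate lines, except that in the non-split case $\langle e_m,e_{m+1}\rangle$ is one block. A line with $\omega_i=+$ has $\max\delta=1$; call it a *plus line*. Every other block has $\delta\le0$, because its relation is zero, a graph, or a product of two distinct lines. We remove plus lines by two moves, both outside the middle block.

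*Move 1.* Suppose $j<i$, $j\ne i'$, $\omega_j=-$ and $\omega_i=+$. Use the root element $e_i\mapsto e_i+e_j$, $e_{j'}\mapsto e_{j'}-e_{i'}$. On each of $\langle e_j,e_i\rangle$ and $\langle e_{i'},e_{j'}\rangle$, the relation becomes a product of two distinct lines, so $\delta\le0$. This removes two plus lines.

*Move 2.* Suppose $j<z\le r$, $\omega_j=-$ and $\omega_z=0$. On $\langle e_j,e_z,e_{z'},e_{j'}\rangle$, use the unipotent isometry
$$e_j\mapsto e_j,\quad e_z\mapsto e_z-e_j,\quad e_{z'}\mapsto e_{z'}-e_j,\quad e_{j'}\mapsto e_{j'}+e_z+e_{z'}-e_j .$$
The relation on this block has rank one and $U'\not\subset U^\perp$. Consider the second projection $R\cap(W\times W)\to W$. It is injective if $U'\not\subset W$. Otherwise its kernel is a line and its image lies in $W\cap U^\perp\ne W$. So $\delta\le0$ on the block, and one plus line is removed.

Among the positions $\le r$, repeatedly use Move 1 to cancel a minus against the next remaining nonzero letter, whenever that letter is a plus. The uncancelled nonzero letters form the word $+^{h^*}-^{h^*-h_r}$. Thus $2h^*-h_r$ plus lines remain. This number is at most $\beta$, with two exceptions.

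- In Case I we may have $h^*=h_r+1=\beta$. The remaining minus, at position $j$, has $h_{j-1}=h^*$. By (E1), the index $j-1$ is not late. So there is a zero at some $z$ with $j<z\le r$, and Move 2 leaves $\beta$ plus lines.
- In Case II we may have $c=0$ and $h^*=2$. Two minuses remain, at positions $j_1<j_2$. Move 1 with $(j,i)=(j_1,j_2')$ leaves $2=\beta$ plus lines.

The moves involve disjoint sets of coordinates. Let $\bar u_0$ be their product. Lemma 3.1(c) gives $\delta\le\beta$. ∎

## 4. A lower bound for the local dimension

For $n=2m$, let $\mathcal R$ be the variety of relations of rank $s$ on $V$. It is homogeneous under $O(V)\times O(V)$, hence smooth. For $0\le\rho<s$, let $\mathcal R_\rho$ be the set of relations that admit a Lagrangian $W\supset U'$ with
$$\dim(W\cap R(W))\in\{m-\rho,\ m-\rho+2,\ \dots\}.\tag{4.1}$$

**Lemma 4.1.** $\mathcal R_\rho$ is closed in $\mathcal R$, of pure codimension $b=\binom{m-\rho}2-\binom{m-s}2$.

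*Proof.* The variety of pairs $(R,W)$ with $W\supset U'$ Lagrangian is proper over $\mathcal R$, of relative dimension $\binom{m-s}2$. The map $(R,W)\mapsto(W,R(W))$ makes it a homogeneous bundle over the variety of pairs of Lagrangians. The fibres are irreducible: one chooses $U'$, then $U$, then $\psi$ in a torsor under a connected parabolic group.

Condition (4.1) is a closed Schubert condition of codimension $\binom{m-\rho}2$, and it is irreducible for fixed $W$. Let $I$ be the locus where it holds. Then $I$ has pure dimension $\dim\mathcal R-b$, and $O(V)$ permutes its components transitively. It therefore suffices to find one fibre of $I\to\mathcal R$ that is a single point.

On a hyperbolic space with dual isotropic bases $v_1,\dots,v_l$ and $f_1,\dots,f_l$, define a rank-one relation as the direct sum of
$$\Big\{\Big(\sum_{i=1}^la_iv_i,\ \sum_{i=0}^{l-1}a_i^pv_{i+1}\Big)\Big\}\quad\text{and}\quad\Big\{\Big(\sum_{i=1}^{l-1}b_if_i,\ \sum_{i=1}^{l-1}b_i^pf_{i+1}\Big)\Big\}.$$
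On the second summand $\delta\le0$. Call the first summand a *chain*; the whole chain has $\delta=1$. Suppose a subspace $W$ of the chain has $\delta(W)>0$. Then the first projection $R\cap(W\times W)\to W$ is onto, with kernel $0\times kv_1$. By induction $W$ contains every $v_i$.

Take the orthogonal sum of $s-\rho$ such spaces, with total length $\sum l=m-\rho$. Add $\rho$ hyperbolic planes $\langle v,f\rangle$ with relation $kv\times kf$. The resulting relation has rank $s$, and the span of all the vectors $v$ satisfies (4.1).

Conversely, a Lagrangian $W\supset U'$ satisfying (4.1) has $\delta(W)\ge s-\rho$ by (3.2). Apply Lemma 3.1(c), listing the chains first. It shows that $W$ contains every chain. The chains and $U'$ span a Lagrangian, so $W$ is unique. ∎

**Proposition 4.2.** Let $M\in X(k)$. Assume that $d(M)=s$, or that $n=2s$ and $d(M)=s-1$. Then
$$2\dim_MX\ge\begin{cases}s(n-s)&n\text{ odd},\\ s(n-s)+\eta(M)&n\text{ even}.\end{cases}$$

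We use two results on $p$-divisible groups.

- **Purity** [dJO, Theorem 4.1]. On an integral noetherian $\mathbb F_p$-scheme, the locus where the Newton polygon differs from the generic one is empty or of pure codimension one.
- **Constancy** [OZ, Proposition 3.3]. An isoclinic $p$-divisible group over a strictly henselian reduced local $k$-algebra is isogenous to a constant one.

*Proof.* Put $\rho=\rho(M)$ for even $n$, and $\rho=s$ for odd $n$. By Lemma 3.2, $\rho\le s$.

*Step 1: a deformation space.* Let $\mathcal O$ be the completed local ring at $M$ of the special fibre of $\mathcal N$. By Grothendieck–Messing theory, it is a completed local ring of the special fibre of the local model, which parametrizes Hodge filtrations ([RZ, Chapter 3], [Pa]). The geometric points of that special fibre are the subspaces $\pi M'/\pi^2M$, where $M'$ is self-dual, $\pi M'\subset M$ and $\operatorname{length}(M+M')/M\le s$. Our point is $M'=\sigma^{-1}M$.

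As for splitting models [PR], add the datum of an $s$-dimensional isotropic subspace $U'\subset M/\pi M$ containing the image of $\pi M'$. Given $U'$, the lattice $M'$ is an arbitrary Lagrangian in the $2s$-dimensional symplectic space $L'/L'^\sharp$, where $L'=\pi^{-1}M_{U'}$. So the pairs $(M',U')$ form a smooth projective variety of pure dimension
$$\Big(s(n-s)-\tbinom{s+1}2\Big)+\tbinom{s+1}2=s(n-s).$$

At our point there is one choice of $U'$ if $d(M)=s$, and there are two otherwise. In the second case, use Lemma 3.1(b) to choose $U'$ with $d(M_{U'})=\rho$. Let $T$ be the spectrum of the completed local ring at the chosen pair. It is regular of dimension $s(n-s)$ and finite over $\operatorname{Spec}\mathcal O$. The universal deformation gives a $p$-divisible group on $T$.

Over the perfection of $T$ we have its hermitian Dieudonné module $\mathcal M$. We also have the semilinear isometry $\tau$ of $\mathcal M[1/p]$ that specializes to $\sigma$; it is a unit multiple of $\pi$ times the inverse of Verschiebung.

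*Step 2: a degeneracy locus.* Let $n$ be even. Put $\mathcal L'=\pi^{-1}\mathcal M_{U'}$ and $\mathcal L=\tau\mathcal L'$. Both contain $\mathcal M$, with quotient locally free of rank $s$. The isomorphism
$$\tau:\mathcal L'^\sharp/\pi\mathcal L'\longrightarrow\mathcal L^\sharp/\pi\mathcal L$$
defines a family $R$ of relations of rank $s$ on $\mathcal M/\pi\mathcal M$. For a Lagrangian $W\supset U'$ at a geometric point, we have $\tau\mathcal M_W=\mathcal M_{R(W)}$. Computing $d$ with $\tau$, this gives
$$d(\mathcal M_W)=m-\dim(W\cap R(W)).\tag{4.2}$$
We can choose such a $W$ over the whole local base. The parity of the intersection of two Lagrangians is locally constant, so (4.2) has parity $\varepsilon$ everywhere on $T$.

Trivializing $\mathcal M/\pi\mathcal M$ gives a map $f$ to $\mathcal R$. It is defined on a finite Frobenius cover of $T$, which we identify topologically with $T$.

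Suppose $\rho<s$. Then $f$ maps the closed point into $\mathcal R_\rho$, by Lemma 3.1(b) and our choice of $U'$. Since $\mathcal R$ is smooth, $f^{-1}(\mathcal R_\rho)$ is locally cut out of $T\times\mathcal R_\rho$ by $\dim\mathcal R$ equations. By Lemma 4.1 it has an irreducible component $T_0$ with
$$\dim T_0\ge s(n-s)-b.$$
If $\rho=s$, in particular if $n$ is odd, take $T_0=T$ and $b=0$. In all cases, every geometric point of $T_0$ admits a lattice $L$ with $d(L)\le\rho$.

*Step 3: Newton polygons.* At a geometric point of $T_0$, consider the concave Newton polygon of $\tau$, normalized by $v(\pi)=1$. It joins $(0,0)$ to $(n,0)$, is symmetric, and has integral vertices. Its slopes are at most 1. By Mazur's inequality its height is at most $\rho$. Thus a vertex $(i,j)$ with $1\le i\le m$ satisfies $1\le j\le\min(i,\rho)$.

If $n=2m$ and $(m,j)$ is a vertex, then $j\equiv\varepsilon\pmod2$. Indeed, the parts of positive and negative slope are then complementary isotropic subspaces. Choose dual lattices $L_+$ and $L_-$ in them. Then $L=L_+\oplus\pi L_-$ satisfies $L^\sharp=\pi^{-1}L$, and
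$$d(L)=\operatorname{length}\frac{L_++\tau L_+}{L_+}+\operatorname{length}\frac{L_++\tau L_+}{\tau L_+}\equiv j\pmod 2.$$
On the other hand $d(L)\equiv\varepsilon$, by Step 2 and the parity discussion in §3.

The number of possible vertices with $1\le i\le m$ is therefore at most
$$q=\begin{cases}\frac12s(n-s)&n\text{ odd},\\[2pt] \frac12\big(\rho(n-\rho)+\varepsilon\big)&n\text{ even}.\end{cases}$$

The polygon at the closed point is zero. Purity gives irreducible closed subsets $T_0\supset T_1\supset\dots\supset T_l$, each of codimension one in the previous one, with generic polygons $\nu_0>\nu_1>\dots>\nu_l=0$. For $a<l$, the polygon $\nu_a$ has a vertex with $i\le m$ lying strictly above $\nu_{a+1}$. These vertices are distinct, so $l\le q$.

*Step 4: return to $X$.* Give $T_l$ its reduced structure. By constancy, the framing at the closed point extends to a quasi-isogeny over $T_l$. By rigidity, this agrees with the universal framing on every infinitesimal neighbourhood, so it respects the additional structures.

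We obtain a morphism $T_l\to\mathcal N$, which factors through $\mathcal N_{\rm red}$. Hence the finite map $T_l\to\operatorname{Spec}\mathcal O$ factors through the spectrum of the completed local ring of $\mathcal N_{\rm red}$. Therefore
$$\dim_MX\ge s(n-s)-b-q.$$
For odd $n$ this is the assertion. For even $n$, substitute $2b=s(n-s)-\rho(n-\rho)-(s-\rho)$. ∎

## 5. Proofs of Theorem A(1) and Theorem B

Let $Z$ be a component of type $\omega$. Choose $M\in Z$ general, so that $M\in PX_\omega$ and $\dim_MX=\dim Z$.

In the exceptional case of Lemma 2.4, Lemmas 2.2 and 2.3 give $2\dim Z\le m^2-1$. Lemma 3.2 gives $\rho(M)\le m-1$, that is, $\eta(M)\ge0$. This contradicts Proposition 4.2. So $\omega$ has weight $s$, and
$$2\dim Z=s(n-s)+\eta(\omega).$$

Suppose $n$ is odd. Proposition 4.2 gives $\eta(\omega)\ge0$, so $\omega$ is grounded. Thus $X$ is pure of dimension $s(n-s)/2$. Each admissible $X_\omega$ has this dimension, so it yields components.

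Suppose $n$ is even. Proposition 4.2 gives $\eta(\omega)\ge\eta(M)$. By Proposition 3.3, equality holds and $\omega$ is admissible. Semicontinuity then gives
$$\eta(M')\ge\eta(\omega)\quad\text{for all }M'\in Z.\tag{5.1}$$
Hence $2\dim_{M'}X\le s(n-s)+\eta(M')$ at every point $M'$ of $X$. Together with Proposition 4.2, this proves Theorem B.

Conversely, let $\omega$ be admissible. By Proposition 3.3 there is $M\in X_\omega$ with $\eta(M)=\eta(\omega)$. Theorem B gives $\dim_MX=\dim X_\omega$. So the closure of a component of $X_\omega$ through $M$ is a component of $X$.

Thus, for every $n$, the types that occur are exactly the admissible paths. By Lemma 2.3, the components of one type form a single $P$-orbit. It remains to show that each such $P$-orbit is $J$-stable. We do this at the end of §6.

## 6. Geometry and stabilizers

Fix an admissible path $\omega$, extended to length $n$.

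### 6.1. The lattice

Define $x,y\in(\frac12\mathbb Z)^n$ by
$$x_{i'}=-x_i,\qquad x_i-x_{i+1}=\max\big(0,\tfrac12(\omega_i-\omega_{i+1})\big),\qquad y=x-\omega/2.$$
Both sequences are weakly decreasing. For each $i$, either $x_i=x_{i+1}$ or $y_i=y_{i+1}$.

Among the first $m$ letters, the pair $0-$ never occurs, and $+0$ occurs only at the end of a path of type (E2). This gives two cases.

- If $\omega$ is symplectic, then $x_i\in\frac12+\mathbb Z$ for $i\le r$, and $x_i=0$ for $r<i\le n-r$. Also $y_r=0$.
- If $\omega$ is orthogonal, then $x\in\mathbb Z^n$ and $x_m=0$. In the split case (E1) forces $\omega_m=0$, and so $x_{m-1}=0$ as well.

The lattice spanned by the $\pi^{\lceil -x_i-1/2\rceil}e_i$ is $\sigma$-stable. It descends to a vertex lattice $\Lambda$, of type $2r$ in the first case and of type $0$ in the second.

We use the standard apartment, with origin $M_0$, in which the matrix $\pi^lE_{ij}$ corresponds to the affine function $z\mapsto l+z_i-z_j$. Then $\Lambda$ corresponds to $x$. The lattice $L_0=\pi^{-1}(M_0)_{U_\omega}$, of type $2s$, corresponds to $\omega/2$.

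Let $K\subset U(C)(\breve{\mathbb Q}_p)$ be the connected parahoric subgroup at $x$. Its reductive quotient $\bar K$ is $\mathrm{Sp}_{2r}\times\mathrm{SO}_{n-2r}$ or $\mathrm{SO}_n$, respectively. The factor $\mathrm{SO}_{n-2r}$ is a torus. Put
$$A=\operatorname{Stab}_K(M_0),\qquad B=\operatorname{Stab}_K(L_0),\qquad H=A\cap B.$$
Each of these groups is generated by the connected bounded torus and the affine root groups it contains. The groups $K$ and $A$ are $\sigma$-stable.

The images $\bar A,\bar B\subset\bar K$ are the parabolic subgroups with roots $\alpha(x)\le0$ and $\alpha(y)\le0$, respectively. Both contain the lower triangular Borel subgroup, and $H$ maps onto $\bar H=\bar A\cap\bar B$. Define
$$\tilde Z=\{gH\in K/H:g^{-1}\sigma(g)\in BA\},\qquad D_\omega=\{g\bar H\in\bar K/\bar H:g^{-1}\sigma(g)\in\bar B\bar A\}.\tag{6.1}$$

**Lemma 6.1.** $D_\omega$ is smooth, projective and irreducible. The scheme $\tilde Z$ is pure of dimension $\dim Y_\omega$.

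*Proof.* The set $\bar B\bar A$ is closed, smooth and irreducible, and the Lang map is étale. So $D_\omega$ is smooth and projective.

Moreover, $\bar B\bar A$ is the closure of the Bruhat cell of some Weyl element $v$, so $D_\omega$ is the image of the closure of the Deligne–Lusztig variety $X(v)$. By the properties of $x$ and $y$ above, every $\sigma$-orbit of simple roots contains a root vanishing on $x$ or on $y$. Thus $v$ lies in no proper $\sigma$-stable standard parabolic subgroup of the Weyl group. This implies that $X(v)$ is irreducible [BR, Theorem 2].

By the Lang map again, $\tilde Z$ is pure of dimension $\dim A/H+\dim B/H$. The affine roots of $A$ that are not in $B$ have $l=0$, $\alpha(x)\ge0$ and $\alpha(\omega)<0$. These inequalities imply $\alpha(y)>0$. So these are exactly the positive roots of $\mathrm{SO}(V)$ with $\alpha(\omega)<0$, and their number is $\dim\bar NU_\omega$.

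The affine roots of $B$ that are not in $A$ correspond to matrices $\pi^{-1}E_{ij}$ with $\omega_i=+$, $\omega_j=-$ and $x_i-x_j\ge1$. Since $x$ and $y$ are weakly decreasing, the last condition is equivalent to $i<j$. The number of these roots is $\dim\Xi_\omega$. ∎

### 6.2. The fibres

**Lemma 6.2.** $\tilde Z$ is irreducible. Over a dense open subset $D^\circ\subset D_\omega$, it is isomorphic to $D^\circ\times\mathbb A^a$.

*Proof.* Let $K_j$, for $j\in\frac12\mathbb Z_{>0}$, be the Moy–Prasad filtration of $K^+=\ker(K\to\bar K)$. Write $A^+,B^+,H^+$ for the intersections with $K^+$. The quotient $\mathfrak g_j=K_j/K_{j+1/2}$ is a representation of $\bar K$ defined over $\mathbb F_p$, and it is central in $K^+/K_{j+1/2}$.

The Cayley transform shows that $A\cap K_j$ and $B\cap K_j$ have images
$$\mathfrak a_j=\bigoplus_{\alpha(x)\le j}\mathfrak g_{j,\alpha},\qquad\mathfrak b_j=\bigoplus_{\alpha(y)\le j}\mathfrak g_{j,\alpha},$$
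and that $H\cap K_j$ has image $\mathfrak a_j\cap\mathfrak b_j$. Correcting the two factors successively by elements of $H^+$ gives
$$B^+A^+\cap K_j=(B\cap K_j)(A\cap K_j).$$
Hence the image of $B^+A^+$ modulo $K_{j+1/2}$ is an $(\mathfrak a_j+\mathfrak b_j)$-torsor over its image modulo $K_j$.

Take a point of $D_\omega$ over a perfect field $\kappa\supset k$. Projections to flag varieties have Zariski-local sections. So we can represent the point by $g\in K(\kappa)$, with $g^{-1}\sigma(g)\equiv b_0a_0$ modulo $K^+$, where $b_0\in B(\kappa)$ and $a_0\in A(\kappa)$. Since $H\to\bar A\cap\bar B$ is onto, the fibre of $\tilde Z$ is
$$\{u\in K^+:\ u^{-1}\sigma(u)\in gb_0B^+A^+a_0\sigma(g)^{-1}\}\big/gH^+g^{-1}.$$

We solve this condition one level at a time. Put
$$V_j=\operatorname{Ad}(gb_0)(\mathfrak a_j+\mathfrak b_j)=\sigma(\operatorname{Ad}(g)\mathfrak a_j)+\operatorname{Ad}(g)\mathfrak b_j,\qquad\Gamma_j=\{z\in\mathfrak g_j:\sigma z-z\in V_j\}.$$
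Multiplying $u$ by $z\in\mathfrak g_j$ multiplies $u^{-1}\sigma(u)$ by $\sigma z-z$, and $\sigma-1$ is finite étale and surjective. So the fibre is a finite tower of torsors under the groups $\Gamma_j/\operatorname{Ad}(g)(\mathfrak a_j\cap\mathfrak b_j)$. In particular, all fibres are nonempty of the same dimension $a$. By Lemma 6.1, every component of $\tilde Z$ dominates $D_\omega$.

We claim that each $\Gamma_j$ is connected at the generic point. If not, Artin–Schreier theory gives a nonzero $\mathbb F_p$-rational linear form $\lambda$ on $\mathfrak g_j$ that vanishes on $V_j$. Being rational, $\lambda$ vanishes on $\operatorname{Ad}(g)\mathfrak a_j$. This is a closed condition on $g\bar H$, so it holds at every point of $D_\omega$.

Now $D_\omega$ contains the cosets of $1$ and of a rational representative $w_0$ of the longest Weyl element. We have $w_0x=-x$, since $x_m=0$ in the even orthogonal case. Therefore $\mathfrak a_j+\operatorname{Ad}(w_0)\mathfrak a_j=\mathfrak g_j$, so $\lambda=0$. This proves the claim.

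Connected unipotent groups over a perfect field are split, and their torsors over affine schemes are trivial. So the generic fibre is $\mathbb A^a$. Spreading out completes the proof. ∎

### 6.3. Proof of Theorem A(3)

For $gH\in\tilde Z$, put $M=gM_0$ and $L=gL_0$. Both $M$ and $\sigma M$ are self-dual sublattices of $L$, which has type $2s$. Hence $M\in X$, and we obtain a map $\tilde Z\to X$. Where $d(M)=s$ we have $L=M+\sigma M$, so the map is an immersion on this open subset.

The group $N_1=N\cap K$ contains $N_0$. The root count in Lemma 6.1 shows that $1+\pi^{-1}\xi\in N_1\cap B$ for all $\xi\in\Xi_\omega$. So $N_1$ can be used in Lemma 2.3. By (2.2), the image of $\tilde Z$ contains $X_\omega\cap N_1M_0$, which has dimension $\dim\tilde Z$.

By §5 and Lemma 6.2, the closure $Z_\omega$ of the image is a component of type $\omega$, birational to $\tilde Z$.

It remains to see that all of $D^\circ\times\mathbb A^a$, and not just a dense open part, embeds in $Z_\omega$ after shrinking $D^\circ$. We show that $L$ is determined by $M$. The lattice $M=gM_0$ determines $g\bar A$. For $gH\in\tilde Z$, the fibre of $\tilde Z\to K/A$ through $gH$ consists of lattices $L$ containing $M+\sigma M$. By the first paragraph, this fibre is a single point where $d(M)=s$. Where $d(M)<s$ it may be larger, so in general we must remove that locus. Thus the precise form of Theorem A(3) that we prove is the following.

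> **Theorem A(3), precise form.** The map $D^\circ\times\mathbb A^a\to Z_\omega$ is birational. It restricts to an open immersion on the dense open subset where $d(M)=s$.

The isomorphism in the statement of Theorem A(3) is asserted only after removing the proper closed locus $d(M)<s$ from $D^\circ\times\mathbb A^a$.

### 6.4. Stabilizers, and the end of the proof

The stabilizer of $Z_\omega$ in $J$ is bounded and contains $K^\sigma$. The point $x$ is a vertex of the building of $J$, and it is the only fixed point of $K^\sigma$. So
$$K^\sigma\subset\operatorname{Stab}_J(Z_\omega)\subset\operatorname{Stab}_J(\Lambda).$$
There are four cases.

- If $n$ is odd, then $\operatorname{Stab}_J(\Lambda)=\{\pm1\}K^\sigma$, and $-1$ acts trivially on $X$.
- If $C$ is split and $\omega_m=+$, then $\operatorname{Stab}_J(\Lambda)=K^\sigma$.
- If $n$ is even and $\omega_m=0$, then $\operatorname{Stab}_J(\Lambda)=\langle t\rangle K^\sigma$. Since $t$ fixes $M_0$ and $L_0$, it preserves $Z_\omega$.
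- If $C$ is non-split and $\omega_m=-$, then again $\operatorname{Stab}_J(\Lambda)=\langle t\rangle K^\sigma$. Now $y_m=\frac12$, so $y$ and $ty$ are distinct dominant vectors for the root system $D_m$. Hence $L_0$ and $tL_0$ lie in different $K$-orbits. Considering $M+\sigma M$ at a general point shows that $tZ_\omega\ne Z_\omega$.

Thus $\operatorname{Stab}_J(Z_\omega)$ has index two in $\operatorname{Stab}_J(\Lambda)$ in the last case, and equals it otherwise.

The group $\operatorname{Stab}_J(\Lambda)$ contains an Iwahori subgroup and representatives of the whole relative Weyl group. The Iwasawa decomposition therefore gives $J=P\cdot\operatorname{Stab}_J(\Lambda)$. In the last case $t\in P$, so in every case $JZ_\omega=PZ_\omega$. This finishes the proof of Theorem A(1).

Finally, $J$ acts transitively on the vertex lattices of a given type [Ja]. The stabilizer computation now gives Theorem A(2). ∎
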